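\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\allowdisplaybreaks

\title[Anomalous spin transport in the Heisenberg chain]{Anomalous spin transport in the isotropic Heisenberg chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the isotropic spin-$1/2$ Heisenberg chain at infinite temperature, whose spin diffusivity $D(t)$ is conjectured to grow like $t^{1/3}$. The main results are a lower bound of this order for a logarithmic time average of $D$, and the upper bound $D(t)\le Ct^{7/9}$. In particular, the spin diffusion constant is infinite and the spin Drude weight is zero. The proofs rest on an operator identity that resembles the change of boundary weights used by Emrah, Janjigian and Sepp\"al\"ainen in stationary last-passage percolation. They involve no Bethe ansatz. As an application, the dynamic structure factor at wavenumber $p$ is shown to have width at least $c|p|^{3/2}$.
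\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper proves that spin transport in the isotropic Heisenberg chain at infinite temperature is faster than diffusive and slower than ballistic. Simulations \cite{Zni,LZP17,LZP19}, experiments \cite{Scheie,Wei} and kinetic theory \cite{GV} indicate that a spin perturbation spreads over a distance $t^{2/3}$ in time $t$, as in the Kardar--Parisi--Zhang (KPZ) class; see the review \cite{BGI}. Our lower bounds have exactly this exponent. As far as we know, earlier unconditional results excluded neither ordinary diffusion nor ballistic spreading.

The difficulty is that, by spin-flip symmetry, the spin current is orthogonal to all the known local and quasilocal conserved quantities. These therefore give no direct information about it. The existing derivations of the exponent pass through the thermodynamic Bethe ansatz and generalized hydrodynamics, neither of which has been justified to the required accuracy. We work instead with an exact coupling of two stationary copies of the chain.

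The method has a parallel in the paper \cite{EJS} of Emrah, Janjigian and Sepp\"al\"ainen on last-passage percolation (LPP). They use a product of one-site exponentials as a Radon--Nikodym derivative that changes the boundary weights and leads to the stationary model. This proves an identity of Rains \cite{Rains}, in which a dynamical expectation is expressed through boundary data alone. Sharp bounds follow from the Cauchy--Schwarz inequality once the free parameter is tuned to the KPZ scale. Our argument uses a product of noncommuting one-site exponentials. The resulting identity is Proposition \ref{PId}.

Our results are as follows, with (i) and (ii) the main ones.
\begin{enumerate}[\normalfont (i)]
\item A lower bound of the conjectured order $t^{1/3}$ for the diffusivity, in a logarithmic time average (Theorem \ref{TLow}).
\item A power-law improvement of the ballistic upper bound (Theorem \ref{TUp}), which shows that the spin Drude weight vanishes.
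\item A lower bound of the conjectured order $|p|^{3/2}$ for the width of the dynamic structure factor at every wavenumber $p$, and an upper bound of order $|p|^{9/8}$ (Theorem \ref{TWidth}).
\end{enumerate}
The upper bounds do not match the lower bounds. Thus we prove one half of the conjectured value $z=3/2$ of the dynamical exponent, namely $z\le3/2$, together with $z\ge 9/8$. We do not treat finite temperatures.

\subsection*{Notation and conventions}
Write $[N]=\{1,\dots,N\}$. Superscripts $a,b,c,e,f$ range over $\{1,2,3\}$, and $\epsilon_{abc}$ is the alternating symbol. The normalized trace is $\tau$, and $\langle A,B\rangle=\tau(A^*B)$. The corresponding norm is $\|A\|_2$, while $\|A\|$ is the operator norm. The normalized partial trace over site $x$ is $\E_x$. An operator \emph{acts on} a set of tensor factors if it is the identity on all the others. The constants $c_0,C_0,C$ are positive and absolute unless stated otherwise, and $C$ may vary from line to line.

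\section{Model and main results}

\subsection{Spin correlations and the diffusivity}

Each site $x\in\bbZ$ carries a copy of $\bbC^2$ with Pauli matrices $\bs_x=(\sigma^1_x,\sigma^2_x,\sigma^3_x)$. The Hamiltonian is
\begin{equation}
H=\sum_x P_x,\qquad P_x=\tfrac12(1+\bs_x\cdot\bs_{x+1}),
\end{equation}
where $P_x$ exchanges the sites $x$ and $x+1$. Let $A(t)$ be the Heisenberg evolution of a local observable $A$ in the infinite chain, so that $\dot A=\ii[H,A]$. The infinite-temperature state is $\tau$. The spin current across the bond $(x,x+1)$ is
\begin{equation}\label{Ej}
\bj_x=-\ii[P_x,\bs_x]=\bs_x\times\bs_{x+1},\qquad \tau(j_x^aj_x^b)=2\delta_{ab}.
\end{equation}
With $Q_x(t)=\int_0^tj^3_x(u)\dd u$, the conservation law reads $\sigma^3_x(t)-\sigma^3_x=Q_{x-1}(t)-Q_x(t)$.

The spin correlation $S(x,t)=\tau(\sigma_x^3(t)\sigma_0^3)$ is real, and even in $x$ and in $t$. For $p\in[-\pi,\pi]$ define
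\begin{equation}\label{EV}
\widehat S(p,t)=\sum_xe^{\ii px}S(x,t),\qquad V_p(t)=\sum_xe^{\ii px}\,\tau\bigl(Q_0(t)Q_x(t)\bigr).
\end{equation}
The terms of these series decay exponentially in $x$ (see Appendix \ref{ALR}). The function $t\mapsto\widehat S(p,t)$ is continuous and positive definite. Hence $\widehat S(p,t)=\int\cos(\omega t)\,\mu_p(\mathrm d\omega)$ for a symmetric probability measure $\mu_p$, the \emph{dynamic structure factor}. The conservation law gives
\begin{equation}\label{EVS}
|1-e^{\ii p}|^2\,V_p(t)=2\bigl(1-\widehat S(p,t)\bigr),\qquad\text{and so}\qquad V_p(t)\le \pi^2p^{-2}.
\end{equation}
Letting $p\to0$ identifies $V_0(t)$ with $\sum_xx^2S(x,t)$. The \emph{diffusivity} is
\begin{equation}\label{ED}
D(t)=\frac{1}{2t}\sum_xx^2S(x,t)=\frac{V_0(t)}{2t}=\int_0^t\Bigl(1-\frac ut\Bigr)\sum_x\tau\bigl(j^3_x(u)j^3_0\bigr)\dd u .
\end{equation}
The last expression is the truncated Green--Kubo integral. Transport is diffusive if $D(t)$ has a finite positive limit. It is ballistic if the \emph{Drude weight} $\lim_{t\to\infty}D(t)/t$ is positive.

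\subsection{The chain with a carrier}

Restrict to the sites $[N]$, where $N\ge2$, and put $H_N=\sum_{x\in[N-1]}P_x$. Fix an integer $d\ge2$ and adjoin a tensor factor $\bbC^d$, called the \emph{carrier}. Let $\bn=(n^1,n^2,n^3)$ be $2/d$ times the spin matrices of the irreducible representation of $SU(2)$ on $\bbC^d$. Then $\|n^a\|\le1$ and
\begin{equation}\label{En}
[n^a,n^b]=\frac{2\ii}{d}\sum_c\epsilon_{abc}n^c,\qquad \bn\cdot\bn=1-d^{-2},\qquad \tau(n^an^b)=\frac{1-d^{-2}}{3}\,\delta_{ab}.
\end{equation}
For large $d$, the carrier is close to a classical unit vector.

For $\alpha\in(0,\pi/2]$ and $x\in[N]$ set
\begin{equation}\label{ER}
\Gamma_x=\bn\cdot\bs_x+\frac1d,\qquad R_x=e^{\ii\alpha\Gamma_x}=\cos\alpha+\ii\sin\alpha\,\Gamma_x .
\end{equation}
The last equality holds because $\Gamma_x^2=1$ by \eqref{En}. Both operators are invariant under simultaneous rotations of the site and the carrier, so they commute with $\bs_x+d\,\bn$. For $x\in[N+1]$ define
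\begin{equation}\label{Epi}
T_x=R_{x-1}\cdots R_1,\qquad \pi_x(A)=T_x^*AT_x,\qquad \bn_x=\pi_x(\bn),\qquad \B=\pi_{N+1},
\end{equation}
with $T_1=1$. These maps are $*$-automorphisms that preserve $\tau$. The operator $\bn_x$ acts on the carrier and the sites to the left of $x$.

It helps to think of a queue that moves from left to right and exchanges spin with each site. Then $d\,\bn_x$ is the content of the queue on arrival at $x$, and $\B$ expresses the output in terms of the input. This picture is borrowed from the box-ball system \cite{TM}. The invariance of $\tau$ takes the place of Burke's theorem, which underlies the stationary LPP \cite{BCS}.

\subsection{A change of boundary weights}

Attach the carrier to either end of the chain:
\begin{equation}
H^{\inn}=H_N+\eta\Gamma_1,\qquad H^{\out}=H_N+\eta\Gamma_N,\qquad \eta=\frac{2\sin^2\alpha}{d}.
\end{equation}

\begin{prop}\label{PId}
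The following identities hold.
\begin{enumerate}[\normalfont (a)]
\item $\B(H^{\out})=H^{\inn}$.
\item $\B(j^3_x)=j^3_x+\ii\,[H^{\inn},d\,n^3_{x+1}]$ for $x\in[N-1]$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{En}, $[\Gamma_x,\Gamma_{x+1}]=(2\ii/d)\,\bn\cdot\bj_x$. By \eqref{Ej}, $\bj_xP_x=-\ii(\bs_{x+1}-\bs_x)$. Therefore
\[
[P_x,R_{x+1}R_x]=[R_x,R_{x+1}]P_x=-\frac{2\sin^2\alpha}{d}(\Gamma_{x+1}-\Gamma_x)=\frac{2\ii\sin\alpha}{d}(R_{x+1}-R_x).
\]
Write $T=T_{N+1}$. The display says that $[P_x,T]$ is $(2\ii\sin\alpha)/d$ times the difference of two products: $T$ with the factor $R_x$ deleted, and $T$ with the factor $R_{x+1}$ deleted. The sum over $x$ telescopes to
\[
[H_N,T]=\frac{2\ii\sin\alpha}{d}\,(TR_1^*-R_N^*T)=\eta\,(T\Gamma_1-\Gamma_NT).
\]
This is (a).

For (b), let $M_x=\sum_{y=x+1}^N\sigma^3_y$. Then $\ii[H_N,M_x]=j^3_x$. Since $\Gamma_1$ commutes with $M_x$, and $\Gamma_y$ commutes with $M_x+dn^3$ for each $y>x$,
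\begin{equation}\label{EM}
\ii[H^{\inn},M_x]=j_x^3=\ii[H^{\out},M_x+dn^3],\qquad \B(M_x+dn^3)=M_x+dn^3_{x+1}.
\end{equation}
Apply $\B$ to the second equality and use (a).
\end{proof}

Fix $p\in[-\pi,\pi]$ and define
\begin{equation}\label{EJ}
J=\sum_{x\in[N-1]}e^{\ii px}j^3_x,\qquad \Phi=d\sum_{x\in[N-1]}e^{\ii px}n^3_{x+1}.
\end{equation}
For $\#\in\{\inn,\out\}$ let $\U^\#_t(A)=e^{\ii tH^\#}Ae^{-\ii tH^\#}$ and $X^\#_t=\int_0^t\U^\#_u(J)\dd u$. Part (a) gives $\B\,\U_t^{\out}=\U_t^{\inn}\B$. Integrating part (b) in time then gives
\begin{equation}\label{EId}
\B(X_t^{\out})-X_t^{\inn}=\U_t^{\inn}(\Phi)-\Phi .
\end{equation}
The left side compares the integrated currents of two stationary chains. The right side is the increment of an observable whose statistics can be computed exactly.

If $\bn$ were the constant vector $(0,0,1)$, then $T_{N+1}$ would be a multiple of $\exp(\ii\alpha\sum_x\sigma^3_x)$, the tilt of the product state by an imaginary magnetic field. It is the counterpart of the product of exponentials in the proof of \cite[Proposition 2.1]{EJS}. The number $1/d$ has the role of the difference between the two boundary parameters there.

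The algebra behind part (a) is classical. Up to a phase, $R_x$ is the higher-spin Lax operator of \cite{KRS}, and the first display of the proof is Sutherland's relation \cite{Sut}. Integrable impurities of this kind go back to \cite{AJ}. The same Lax operators generate the quasilocal charges of \cite{IMP}, which are scalars under rotations. Here we keep the carrier as a dynamical variable and use the vector $\bn_x$, which is not conserved.

\subsection{Lower bound for the diffusivity}

\begin{thm}\label{TLow}
There exists $c_0>0$ such that
\[
\int_0^tD(u)\,\frac{\mathrm du}{u}\ge c_0\,t^{1/3}\qquad\text{for all }t\ge1.
\]
\end{thm}

The best unconditional lower bound known to us is the positive constant obtained by Prosen \cite{Pro14} from a quadratically extensive almost conserved operator. Medenjak, Karrasch and Prosen \cite{MKP} bounded the diffusion constant by the curvature of the Drude weight in the magnetization. Ilievski, De Nardis, Medenjak and Prosen \cite{IDMP} evaluated this curvature within generalized hydrodynamics and found it to be infinite. Doyon \cite{Doy} derived superdiffusive exponents for general systems under clustering hypotheses on dynamical three-point functions. As in these works, we bound $D$ through the overlap of the current with a slow observable. The new point is that \eqref{EId} controls the time variation of that observable by the current itself.

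The exponent $1/3$ was explained by Gopalakrishnan and Vasseur \cite{GV}. In their kinetic argument, transport at time $t$ is dominated by bound states of about $t^{1/3}$ magnons. The carrier dimension in our proof corresponds to this size.

\subsection{Upper bound for the diffusivity}

\begin{thm}\label{TUp}
There exists $C_0>0$ such that $V_p(t)\le C_0\,t^{16/9}$ for all $t\ge1$ and $p\in[-\pi,\pi]$. In particular, $D(t)\le C_0\,t^{7/9}$ for $t\ge1$.
\end{thm}

The trivial bound is $D(t)\le t$. Whether the Drude weight of the isotropic chain vanishes has long been debated; see \cite{BHK}. Arguments for its vanishing were given in \cite{Zot,CPC} on the basis of the string description of Bethe states. We know of no earlier proof free of such input. By contrast, the Drude weight is positive at a dense set of easy-plane anisotropies \cite{Pro11}.

\begin{cor}\label{CExp}
The Drude weight is zero and $\limsup_{t\to\infty}t^{-1/3}D(t)>0$. If $\sum_xx^2S(x,t)=t^{2/z+o(1)}$ as $t\to\infty$, then $9/8\le z\le3/2$.
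\end{cor}

\subsection{Width of the dynamic structure factor}

Measure the width of the spectral line at wavenumber $p$ by
\[
\Lambda(p)=\int_{\bbR}|\omega|\,\mu_p(\mathrm d\omega).
\]

\begin{thm}\label{TWidth}
There exist $c_0,C_0>0$ such that
\[
c_0\,|p|^{3/2}\le\Lambda(p)\le C_0\,|p|^{9/8}\qquad\text{for all }p\in[-\pi,\pi].
\]
\end{thm}

A diffusive bound $1-\widehat S(p,t)\le Cp^2t$ would force $\Lambda(p)=O(p^2\log(1/|p|))$ as $p\to0$. The KPZ scaling form observed in \cite{LZP19} predicts that $\Lambda(p)$ has order $|p|^{3/2}$.

\section{Proof of Theorem \ref{TLow}}

We first compute the norm of $\Phi$ and its overlap with $J$. Put
\[
\gamma=\frac{4\sin^2\alpha}{d^2}\in(0,1].
\]
Applying $\pi_x$ to Lemma \ref{LSite}(b) gives the recursion
\begin{equation}\label{ERec}
n^a_{x+1}=(1-\gamma)\,n^a_x+\frac1d\sum_b\pi_x(K^{ab})\,\sigma^b_x ,
\end{equation}
where the operators $K^{ab}$ act on the carrier and are defined in \eqref{EK}. In particular, $\E_x(\bn_{x+1})=(1-\gamma)\bn_x$. Consequently, if $A$ acts on the carrier and the sites to the left of $y$, then
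\begin{equation}\label{EDecay}
\langle A,n^a_x\rangle=(1-\gamma)^{x-y}\langle A,n_y^a\rangle\qquad\text{for }x\ge y.
\end{equation}

\begin{lem}\label{LStat}
Let $d\ge2$, $\alpha\in(0,\pi/2]$ and $p\in[-\pi,\pi]$. Then
\begin{enumerate}[\normalfont (a)]
\item $\|J\|_2^2=2(N-1)$ and $\|\Phi\|_2^2\le 2d^2N/(3\gamma)$,
\item $\displaystyle\lim_{N\to\infty}\frac{\langle J,\Phi\rangle}{N}=\frac{2d\gamma\,(1-d^{-2})\sin2\alpha}{3\,(e^{-\ii p}-1+\gamma)}$.
\end{enumerate}
\end{lem}

\begin{proof}
The operators $j_x^3$ are orthogonal, which gives the first claim in (a). By \eqref{En} and \eqref{EDecay},
\[
\langle n_y^3,n_x^3\rangle=\tfrac13(1-d^{-2})(1-\gamma)^{|x-y|}.
\]
The second claim follows from $\sum_{x\in\bbZ}(1-\gamma)^{|x|}\le2/\gamma$.

For (b), note that $\langle j_y^3,n^3_x\rangle=0$ when $x\le y+1$, because $\E_{y+1}(j^3_y)=0$. When $x\ge y+2$, \eqref{EDecay} gives
\[
\langle j_y^3,n^3_x\rangle=(1-\gamma)^{x-y-2}\,\theta,\qquad\theta=\langle j^3_y,n^3_{y+2}\rangle.
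\]
By rotation invariance, $3\theta=\sum_a\tau(j_y^an^a_{y+2})$. Insert $j_y^a=\sum_{b,c}\epsilon_{acb}\sigma_y^c\sigma^b_{y+1}$ and use \eqref{ERec} and \eqref{EKid}, first at site $y+1$ and then at site $y$:
\begin{align*}
3\theta&=\frac1d\sum_{a,b,c}\epsilon_{acb}\,\tau\bigl(\sigma^c_y\,\pi_{y+1}(K^{ab})\bigr)=\frac{2\sin2\alpha}{d}\sum_c\tau(\sigma_y^cn^c_{y+1})\\
&=\frac{2\sin2\alpha}{d^2}\sum_c\tau(K^{cc})=2\gamma(1-d^{-2})\sin2\alpha .
\end{align*}
Finally, $N^{-1}\langle J,\Phi\rangle$ converges to $d\theta\sum_{l\ge1}e^{\ii pl}(1-\gamma)^{l-1}$, which is the stated value.
\end{proof}

The next lemma is the source of both lower bounds. Its proof combines \eqref{EId} with the Cauchy--Schwarz inequality on dyadic time scales, in the manner of Young's estimate for Stieltjes integrals \cite{Young}.

\begin{lem}\label{LMain}
For every integer $d\ge2$, $p\in[-\pi,\pi]$ and $t>0$,
\[
\frac{d}{2+|p|d^2}\le\sum_{l=1}^\infty\frac{V_p(2^{-l}t)}{2^{-l}t}+\frac{d^2\sqrt{V_p(t)}}{t}.
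\]
\end{lem}

\begin{proof}
Take $\alpha=\pi/4$, so that $\gamma=2/d^2$. By Lemma \ref{LStat},
\begin{equation}\label{EStat}
\|\Phi\|_2\le d^2\sqrt N,\qquad \lim_{N\to\infty}\frac{|\langle J,\Phi\rangle|}{N}\ge\frac{d\gamma}{2(\gamma+|p|)}=\frac{d}{2+|p|d^2}.
\end{equation}
Let $h(u)=u^{-1}\langle X_u^{\inn},\Phi\rangle$. Then $h(u)\to\langle J,\Phi\rangle$ as $u\downarrow0$. Since $X^{\inn}_{2u}=X^{\inn}_u+\U^{\inn}_u(X^{\inn}_u)$ and $\U_u^{\inn}$ preserves the inner product,
\[
h(2u)-h(u)=\frac1{2u}\bigl\langle\U_u^{\inn}(X^{\inn}_u)-X_u^{\inn},\Phi\bigr\rangle=\frac1{2u}\bigl\langle\U_u^{\inn}(X_u^{\inn}),\Phi-\U_u^{\inn}(\Phi)\bigr\rangle .
\]
Because $\B$ is an isometry, \eqref{EId} bounds $\|\Phi-\U_u^{\inn}(\Phi)\|_2$ by $\|X_u^{\inn}\|_2+\|X_u^{\out}\|_2$. Summing over $u=2^{-l}t$ gives
\[
|\langle J,\Phi\rangle|\le\sum_{l=1}^\infty\frac{\|X^{\inn}_u\|_2\bigl(\|X^{\inn}_u\|_2+\|X^{\out}_u\|_2\bigr)}{2u}\bigg|_{u=2^{-l}t}+\frac{\|X_t^{\inn}\|_2\,\|\Phi\|_2}{t}.
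\]
Divide by $N$ and let $N\to\infty$. By Lemma \ref{LLim}, $N^{-1}\|X_u^\#\|_2^2\to V_p(u)$ for both choices of $\#$. The bound $N^{-1}\|X^\#_u\|_2^2\le2u^2$ justifies taking the limit term by term. Now use \eqref{EStat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TLow}]
Let
\[
F=F(t)=\sum_{l\ge0}\frac{V_0(2^{-l}t)}{2^{-l}t}.
\]
This is finite because $V_0(u)\le2u^2$. Choose $d=\lfloor4F\rfloor+2$. Lemma \ref{LMain} with $p=0$ gives
\[
\frac d2\le F+d^2\sqrt{\frac Ft}\le\frac d4+\frac{d^{5/2}}{2\sqrt t}.
\]
Hence $4F(t)+2\ge d\ge(t/4)^{1/3}$ for every $t>0$. Moreover,
\[
\int_{t/2}^tF(u)\,\frac{\mathrm du}{u}=\int_0^t\frac{V_0(u)}{u^2}\dd u=2\int_0^tD(u)\,\frac{\mathrm du}u .
\]
This proves the theorem for large $t$. The remaining $t\ge1$ are covered by decreasing $c_0$, since $D\ge0$ and $D(u)\sim u$ as $u\downarrow0$.
\end{proof}

\section{Proof of Theorem \ref{TUp}}

Throughout this section $\alpha=\pi/2$, so $R_x=\ii\Gamma_x$. We send $m$ carriers through the chain in succession. Each changes the current by a time derivative, by Proposition \ref{PId}. Each also approximately rotates the current about its own axis. The axes are independent, so the average of the successive outputs is small.

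\subsection{Carriers in series}

Adjoin $m$ copies of $\bbC^d$. A superscript $(k)$ indicates that an object of Section 2 is built from the $k$th carrier. Abbreviate $\B_k=\B^{(k)}$ and $\B_{[k]}=\B_1\circ\dots\circ\B_k$, with $\B_{[0]}$ the identity.

\begin{lem}\label{LSeries}
There is a self-adjoint operator $A_0$, acting on site $1$ and the carriers and not depending on $N$, with the following property. For each $k\in[m]$,
\[
\B_{[k]}(J)=J+\ii\,[H_N+A_0,\Psi_k]\qquad\text{for some $\Psi_k$ with }\|\Psi_k\|_2\le kd^2\sqrt N .
\]
\end{lem}

\begin{proof}
Starting from $A_m=0$ and $B_0=0$, define
\[
A_{k-1}=\eta\Gamma_1^{(k)}+R_1^{(k)*}A_kR_1^{(k)},\qquad B_k=\eta\Gamma_N^{(k)}+R^{(k)}_NB_{k-1}R_N^{(k)*}\qquad\text{for }k\in[m].
\]
Then $A_k$ acts on site $1$ and the carriers $k+1,\dots,m$. The operator $B_k$ acts on site $N$ and the carriers $1,\dots,k$, and it commutes with $\sigma_N^3+dW_k$, where $W_k=\sum_{l\le k}n^{3,(l)}$. From the supports of these operators,
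\[
\B_k(A_k)=R_1^{(k)*}A_kR_1^{(k)},\qquad \B_k\bigl(R^{(k)}_NB_{k-1}R_N^{(k)*}\bigr)=B_{k-1}.
\]
Put $H^{[k]}=H_N+A_k+B_k$. Proposition \ref{PId}(a) now gives $\B_k(H^{[k]})=H^{[k-1]}$.

As in \eqref{EM}, we have $j^3_x=\ii[H^{[k]},M_x+dW_k]$ for $0\le k\le m$, and
\[
\B_k(M_x+dW_k)=M_x+dW_{k-1}+d\,n^{3,(k)}_{x+1}\qquad\text{for }k\in[m].
\]
Therefore $\B_k(J)=J+\ii[H^{[k-1]},\Phi^{(k)}]$. Apply $\B_{[k-1]}$, which maps $H^{[k-1]}$ to $H^{[0]}=H_N+A_0$, and sum over $k$. This gives the identity with $\Psi_k=\sum_{l\le k}\B_{[l-1]}(\Phi^{(l)})$. The norm bound follows from Lemma \ref{LStat}(a) with $\gamma=4/d^2$.
\end{proof}

\subsection{Rotation of the current}

For a single carrier let $G^{ab}=2n^an^b-\delta_{ab}$. If $\bn$ were a classical unit vector, $G$ would be the rotation by $\pi$ about $\bn$.

\begin{lem}\label{LRot}
The following statements hold.
\begin{enumerate}[\normalfont (a)]
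\item The block matrix $G$ has operator norm at most $1$, and $\tau(G^{ab})=g\,\delta_{ab}$ with $|g|\le1/2$.
\item One has $R_x^*R_{x+1}^*\,j_x^a\,R_{x+1}R_x=\sum_bG^{ab}j_x^b+r^a_x$, where $r_x^a$ acts on the carrier and the sites $x,x+1$, and
\[
\|r^a_x\|\le C/d,\qquad \E_x\E_{x+1}(r^a_x)=0.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $v$ be the column with entries $n^a$. Then $v^*v\le1$, so $0\le vv^*\le1$, and $G=2vv^*-1$ is a contraction. By \eqref{En}, $g=-\frac13-\frac23d^{-2}$. This proves (a).

For (b), write $\approx$ for equality up to an error of operator norm $C/d$. By Lemma \ref{LSite}(a) and \eqref{En}, $\Gamma_x\sigma_x^b\Gamma_x\approx\sum_fG^{bf}\sigma_x^f$ and $\Gamma_xG^{ce}\Gamma_x\approx G^{ce}$. Since $\Gamma_{x+1}$ commutes with $\bs_x$,
\[
\Gamma_x\Gamma_{x+1}j_x^a\Gamma_{x+1}\Gamma_x=\sum_{b,c}\epsilon_{abc}\,\Gamma_x\sigma^b_x\bigl(\Gamma_{x+1}\sigma_{x+1}^c\Gamma_{x+1}\bigr)\Gamma_x\approx\sum_{b,c,e,f}\epsilon_{abc}\,G^{bf}G^{ce}\,\sigma_x^f\sigma^e_{x+1}.
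\]
If the $n^a$ were commuting variables, the cofactor matrix of $G$ would be $G+2(1-\bn\cdot\bn)I$. By \eqref{En}, reordering factors in a polynomial of degree four costs at most $C/d$, and $1-\bn\cdot\bn=d^{-2}$. Hence the last sum is $\approx\sum_bG^{ab}j_x^b$, which bounds $\|r_x^a\|$.

The partial trace of $\sum_bG^{ab}j_x^b$ over the two sites is zero. By Lemma \ref{LSite}(a),
\[
\E_{x+1}\bigl(\Gamma_{x+1}j_x^a\Gamma_{x+1}\bigr)=\frac4d\,(\bs_x\times\bn)^a=\frac{2\ii}{d}\,[\sigma_x^a,\Gamma_x].
\]
Conjugation by the involution $\Gamma_x$ changes the sign of this commutator, and $\E_x$ annihilates it. Thus $\E_x\E_{x+1}(r_x^a)=0$.
\end{proof}

The exact vanishing of this partial trace is the reason for choosing $\alpha=\pi/2$. It makes the errors at distant sites orthogonal in the next proof.

\begin{lem}\label{LAvg}
For all $m\ge1$, $d\ge2$ and $p\in[-\pi,\pi]$,
\[
\Bigl\|\frac1m\sum_{k=1}^m\B_{[k]}(J)\Bigr\|_2\le C\sqrt N\Bigl(\frac1{\sqrt m}+\frac md\Bigr).
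\]
\end{lem}

\begin{proof}
Fix $k\in[m]$. For $l\in[k]$ and $x\in[N-1]$ define
\[
Y_l^b(x)=\pi_x^{(l)}\circ\dots\circ\pi_x^{(k)}\Bigl(\bigl(G^{(k)}G^{(k-1)}\cdots G^{(l)}\bigr)^{3b}\Bigr),\qquad Y_{k+1}^b(x)=\delta_{3b}.
\]
The operator $Y_l^b(x)$ acts on the carriers $l,\dots,k$ and the sites to the left of $x$. Its operator norm is at most $1$ by Lemma \ref{LRot}(a). The entries of $G^{(l)}$ are fixed by $\pi_x^{(l')}$ when $l'\ne l$. Therefore
\[
Y^c_l(x)=\pi_x^{(l)}\Bigl(\sum_bY_{l+1}^b(x)\,G^{bc,(l)}\Bigr).
\]
For $y\ge x$, the factors $R_y^{(l)}$ commute with $Y^b_{l+1}(x)$. Lemma \ref{LRot}(b) then gives
\begin{equation}\label{EStep}
\B_l\Bigl(\sum_bY^b_{l+1}(x)j_x^b\Bigr)=\sum_cY_l^c(x)j_x^c+Z_l(x),\qquad Z_l(x)=\pi_x^{(l)}\Bigl(\sum_bY^b_{l+1}(x)\,r_x^{b,(l)}\Bigr).
\end{equation}
The error $Z_l(x)$ has norm at most $C/d$ and involves no site to the right of $x+1$. It is annihilated by $\E_x\E_{x+1}$. Hence $Z_l(x)$ and $Z_l(x')$ are orthogonal when $|x-x'|\ge2$, and
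\[
\Bigl\|\sum_xe^{\ii px}Z_l(x)\Bigr\|_2\le \frac{C\sqrt N}{d}.
\]
Use \eqref{EStep} for $l=k,k-1,\dots,1$ and recall that each $\B_l$ is an isometry. Writing $O_k=G^{(k)}\cdots G^{(1)}$ and $\Pi_x=\pi_x^{(1)}\circ\dots\circ\pi_x^{(m)}$, we obtain
\begin{equation}\label{EApprox}
\Bigl\|\B_{[k]}(J)-\sum_xe^{\ii px}\sum_b\Pi_x(O_k^{3b})\,j_x^b\Bigr\|_2\le\frac{Ck\sqrt N}{d}.
\end{equation}

It remains to average the main terms over $k$. Let $\overline O=m^{-1}\sum_{k\in[m]}O_k$. The operator $\Pi_x(\overline O^{3b})$ involves only sites to the left of $x$, and $\E_{x+1}(j^b_x)=0$. So the terms with different $x$ are orthogonal, and by \eqref{Ej},
\[
\Bigl\|\sum_xe^{\ii px}\sum_b\Pi_x(\overline O^{3b})j_x^b\Bigr\|_2^2=2(N-1)\sum_b\|\overline O^{3b}\|_2^2 .
\]
For $k'\ge k$, the partial trace of $O_{k'}$ over the carriers $k+1,\dots,k'$ equals $g^{k'-k}O_k$. Also $\sum_b\|O_k^{3b}\|_2^2\le1$, since $O_k$ is a contraction. Therefore
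\[
\sum_b\|\overline O^{3b}\|_2^2\le\frac1{m^2}\sum_{k,k'\in[m]}2^{-|k-k'|}\le\frac3m .
\]
Together with \eqref{EApprox}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TUp}]
Put $H'=H_N+A_0$. Averaging Lemma \ref{LSeries} over $k$ gives
\[
J=\frac1m\sum_{k=1}^m\B_{[k]}(J)-\ii\,[H',\Psi],\qquad\|\Psi\|_2\le md^2\sqrt N .
\]
Evolve this identity with $H'$ and integrate over $[0,t]$. The commutator contributes at most $2\|\Psi\|_2$ to the norm. By Lemma \ref{LAvg},
\[
\frac1{\sqrt N}\Bigl\|\int_0^te^{\ii uH'}Je^{-\ii uH'}\dd u\Bigr\|_2\le Ct\Bigl(\frac1{\sqrt m}+\frac md\Bigr)+2md^2 .
\]
Let $N\to\infty$ with $t,m,d$ fixed. The left side tends to $\sqrt{V_p(t)}$ by Lemma \ref{LLim}. For $t\ge1$, the choice $m=\lceil t^{2/9}\rceil$ and $d=\lceil m^{3/2}\rceil+1$ makes the right side at most $Ct^{8/9}$.
\end{proof}

\section{Proofs of Corollary \ref{CExp} and Theorem \ref{TWidth}}

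\begin{proof}[Proof of Corollary \ref{CExp}]
Theorem \ref{TUp} gives $D(t)/t\to0$. If $D(t)=o(t^{1/3})$, then $\int_0^tD(u)u^{-1}\dd u=o(t^{1/3})$, contrary to Theorem \ref{TLow}. By \eqref{ED}, these two bounds give $4/3\le2/z\le16/9$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TWidth}]
The case $p=0$ is trivial because $\widehat S(0,t)=1$. Let $p\ne0$. Since $\int_0^\infty(1-\cos\omega u)u^{-2}\dd u=\pi|\omega|/2$, \eqref{EVS} gives
\begin{equation}\label{EWidth}
\Lambda(p)=\frac{|1-e^{\ii p}|^2}{\pi}\int_0^\infty\frac{V_p(u)}{u^2}\dd u .
\end{equation}
The factor $|1-e^{\ii p}|$ lies between $2|p|/\pi$ and $|p|$.

For the lower bound, take $d=\lfloor|p|^{-1/2}\rfloor+2$, so that $|p|d^2\le21$. Apply Lemma \ref{LMain} at time $2^kt$ and let $k\to\infty$. The last term there tends to zero, because $V_p$ is bounded by \eqref{EVS}. Thus
\[
\sum_{l\in\bbZ}\frac{V_p(2^lt)}{2^lt}\ge\frac{|p|^{-1/2}}{23}\qquad\text{for all }t>0.
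\]
Integrating against $\mathrm dt/t$ over $[1,2]$ shows that the integral in \eqref{EWidth} is at least $(\log2)|p|^{-1/2}/23$.

For the upper bound, we have $V_p(u)\le Cu^{16/9}$ for all $u>0$, by Theorem \ref{TUp} and the bound $V_p(u)\le2u^2$. Use this for $u\le|p|^{-9/8}$, and use \eqref{EVS} for larger $u$. The integral in \eqref{EWidth} is then at most $C|p|^{-7/8}$.
\end{proof}

\appendix
\section{}

\subsection{Some one-site identities}

We drop the site index in \eqref{ER} and define
\begin{equation}\label{EK}
K^{ab}=2(1-d^{-2})\sin^2\alpha\;\delta_{ab}-\sin^2\alpha\,(n^an^b+n^bn^a)+\sin2\alpha\sum_c\epsilon_{acb}\,n^c .
\end{equation}
Recall that $\gamma=4d^{-2}\sin^2\alpha$. From \eqref{En},
\begin{equation}\label{EKid}
\sum_{a,b}\epsilon_{acb}K^{ab}=2\sin2\alpha\;n^c,\qquad\sum_c\tau(K^{cc})=d^2\gamma\,(1-d^{-2}).
\end{equation}

\begin{lem}\label{LSite}
The following identities hold.
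\begin{enumerate}[\normalfont (a)]
\item $[\sigma^a,\Gamma]=2\ii\,(\bn\times\bs)^a$ and $\displaystyle\Gamma\sigma^a\Gamma=\sum_b(n^an^b+n^bn^a)\sigma^b-(1-2d^{-2})\sigma^a+\frac4dn^a$.
\item $\displaystyle R^*n^aR=(1-\gamma)n^a+\frac1d\sum_bK^{ab}\sigma^b$.
\end{enumerate}
\end{lem}

\begin{proof}
The commutator in (a) follows from $[\sigma^a,\sigma^b]=2\ii\sum_c\epsilon_{abc}\sigma^c$. Next,
\[
\Gamma\sigma^a\Gamma=\sum_{b,c}n^bn^c\,\sigma^b\sigma^a\sigma^c+\frac2dn^a+\frac{\sigma^a}{d^2},\qquad\sigma^b\sigma^a\sigma^c=\delta_{ab}\sigma^c+\delta_{ac}\sigma^b-\delta_{bc}\sigma^a+\ii\epsilon_{bac}.
\]
By \eqref{En}, $\ii\sum_{b,c}\epsilon_{bac}n^bn^c=2n^a/d$ and $\bn\cdot\bn=1-d^{-2}$. This proves (a). It follows that
\[
R^*\sigma^aR=\cos^2\alpha\;\sigma^a+\ii\sin\alpha\cos\alpha\,[\sigma^a,\Gamma]+\sin^2\alpha\;\Gamma\sigma^a\Gamma=\sigma^a-\sum_bK^{ab}\sigma^b+d\gamma\,n^a .
\]
Since $R$ commutes with $\sigma^a+dn^a$, this implies (b).
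\end{proof}

\subsection{Removing the boundary terms}\label{ALR}

We use the following standard consequence of the Lieb--Robinson bound \cite{LR,NSY}. Consider a finite or infinite chain with nearest-neighbor interactions of norm at most $M$, and let $t>0$. There is $C=C(M,t)$ such that the following holds for every observable $A$ on the sites $x,x+1$, every $|u|\le t$ and every $r\ge1$. The evolution of $A$ at time $u$ differs in operator norm by at most $C\|A\|e^{-r}$ from its evolution under the interactions within distance $r$ of $x$.

\begin{lem}\label{LLim}
Let $H'=H_N+A+B$. Here $A$ acts on site $1$ and a finite-dimensional space, $B$ acts on site $N$ and a second finite-dimensional space, and both are self-adjoint and do not depend on $N$. Then for all $t\ge0$ and $p\in[-\pi,\pi]$,
\[
\lim_{N\to\infty}\frac1N\Bigl\|\int_0^te^{\ii uH'}Je^{-\ii uH'}\dd u\Bigr\|_2^2=V_p(t).
\]
In particular, $0\le V_p(t)\le2t^2$.
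\end{lem}

\begin{proof}
Regard the two extra spaces as sites $0$ and $N+1$, so that $H'$ is a nearest-neighbor Hamiltonian. Let $Q_x'$ be the analogue of $Q_x=Q_x(t)$ for $H'$. Constants in this proof may depend on $t$, $A$ and $B$.

The local approximations of $Q_x$ and $Q'_x$ have zero trace, and $\tau$ is a product state. Hence $|\tau(Q_xQ_y)|$ and $|\tau(Q_x'Q_y')|$ are at most $Ce^{-|x-y|/3}$. The same argument gives the decay of $S(x,t)$. The two local approximations coincide if they avoid the ends of the chain, so $\|Q_x-Q_x'\|\le Ce^{-\min(x,N-x)}$. These bounds imply
\[
\sum_{x,y\in[N-1]}\bigl|\tau(Q'_xQ'_y)-\tau(Q_xQ_y)\bigr|\le C .
\]
By translation invariance, $N^{-1}\sum_{x,y\in[N-1]}e^{\ii p(y-x)}\tau(Q_xQ_y)\to V_p(t)$. The last claim follows from $\|J\|_2^2=2(N-1)$.
\end{proof}

\end{document}
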